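\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\Fbar}{\overline{\mathbb{F}}_2}
\newcommand{\calA}{\mathcal{A}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calY}{\mathcal{Y}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\frm}{\mathfrak{m}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Rat}{Rat}

\begin{document}

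\title[Galois orbits of hyperbolic centers]{Galois orbits of hyperbolic centers\\ of quadratic rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{37P15, 37P45, 11R09, 37P20}

\begin{abstract}
We study the Galois action on the centers of the hyperbolic components in the moduli space
of quadratic rational maps. Galois conjugate centers have the same critical portrait.
We prove that the converse holds for almost all centers.
More precisely, consider the maps for which one critical point has period $n\geq 3$,
and the other enters its cycle at a prescribed point after exactly $m$ steps.
We show that these maps form a single Galois orbit whenever $m\geq \log_2 n+C$,
where $C$ is an absolute constant.
This is an analogue, in the full moduli space, of the conjectured irreducibility
of Gleason and Misiurewicz polynomials.
The orbits in question split into exponentially many pieces over $\QQ_2$,
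and we join the pieces by means of an auxiliary function and a $2$-adic Schwarz lemma.
\end{abstract}

\maketitle

\section{Introduction}
Let $f\in\CC(z)$ have degree $2$, and write $f^k$ for its $k$-th iterate.
If the forward orbit of a point $x$ is finite, its \emph{tail length} is the least
$m\geq 0$ for which $f^m(x)$ is periodic.
The map $f$ has two critical points, and it is called \emph{postcritically finite}, or \emph{PCF},
if both have finite orbits.
The \emph{portrait} of a PCF map is the directed graph formed by these two orbits, with the
critical points marked. Its \emph{size} is its number of vertices.

We work with maps up to M\"obius conjugacy, that is, with points of the moduli space $\calM_2$.
By Thurston rigidity \cite{DH}, each portrait is realized by only finitely many points of $\calM_2$,
and these are algebraic. The group $\Gal(\Qbar/\QQ)$ permutes them.

\begin{question}
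\label{ques:main}
For which portraits is this action transitive?
\end{question}

If one critical point is fixed, then $f$ is conjugate to some $z^2+c$, and
Question~\ref{ques:main} asks whether the quadratic Gleason and Misiurewicz polynomials are irreducible.
They are expected to be; see Milnor \cite[Remark~3.5]{Mil14} and Benedetto and Goksel
\cite[Conjecture~1.1, Question~1.2]{BG}.
Goksel \cite{Gok19,Gok20} and Buff, Epstein, and Koch \cite{BEK} proved irreducibility
for all tail lengths when the period is at most $3$.
Their arguments are of Eisenstein type, and they succeed because the polynomials
are already irreducible over $\QQ_2$. This fails for larger periods.

In this paper, we consider Question~\ref{ques:main} for hyperbolic maps in all of $\calM_2$.
A PCF map is a \emph{center} if each critical orbit contains a periodic critical point.
Every hyperbolic component of $\calM_2$ whose maps have connected Julia set contains exactly one center
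\cite{Rees,Mil12}. A center is \emph{bitransitive} if its critical points lie in one cycle,
\emph{disjoint} if they lie in two different cycles, and a \emph{capture} if only one of them is periodic.
We say that a capture has \emph{type} $(m,n,\ell)$ if one critical point $\omega_1$ has exact period $n$,
the other critical point $\omega_2$ has tail length $m$, and
\[ f^m(\omega_2)=f^{\ell+1}(\omega_1). \]
A critical value has only one preimage, so $m\geq 2$, and we may take $1\leq \ell\leq n-1$.
Specifying the type is the same as specifying the portrait.
Let $\calC_{m,n,\ell}\subseteq\calM_2(\Qbar)$ be the set of captures of this type,
and set $\nu(n):=\sum_{k|n}\mu(n/k)2^k$.

\begin{thm}
\label{thm:main}
There is an absolute constant $C$ with the following property.
Let $n\geq 3$, let $1\leq\ell\leq n-1$, and let $m\geq \log_2 n+C$.
Then $\calC_{m,n,\ell}$ is a single $\Gal(\Qbar/\QQ)$-orbit.
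It has at least $(2^{m-1}-1)\nu(n)/6$ elements.
\end{thm}

Most centers are captures with a long tail, and so we obtain the following.

\begin{cor}
\label{cor:density}
Among the centers in $\calM_2$ whose portrait has size $k$, a proportion $1-O((\log k)/k)$
are Galois conjugate to every center with the same portrait.
\end{cor}

\begin{remark}
Theorem~\ref{thm:main} says nothing about bitransitive or disjoint centers.
In particular, we do not prove the irreducibility of Gleason polynomials.
\end{remark}

To describe the proof, we fix some notation for the rest of the paper. Let $n\geq 3$.
A quadratic map with a marked critical point of exact period $n$ is conjugate, in a unique way, to a map
\[ f(z)=f_{t,c}(z):=\frac{c}{z^2-2tz+c}, \qquad c\neq 0, \]
with the marked point at $\infty$. Here $\infty\mapsto 0\mapsto 1$, the second critical point is $t$,
and $f(2t-z)=f(z)$. Define rational functions of $(t,c)$ by
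\[ z_i:=f^i(\infty), \qquad y_i:=f^i(t), \qquad P:=z_{n-1}^2-2tz_{n-1}+c. \]
Let $V_n$ be the curve of parameters $(t,c)$ for which $\infty$ has exact period $n$.
It is the critically marked form of Milnor's curve $\mathrm{Per}_n(0)$ \cite{Mil93}.
It is defined over $\QQ$, it is locally cut out by $P$,
and it is smooth by the transversality of critical relations \cite{LSS}.
We regard $\calC_{m,n,\ell}$ as a subset of $V_n$. Its points are zeros of
\begin{equation}
\label{eq:Qdef}
Q:=(y_{m-1}+z_\ell-2t)\cdot
\begin{cases} (t-z_\ell)^{-1} & \text{ if } n\mid m-1,\\ 1 & \text{ if } n\nmid m-1. \end{cases}
\end{equation}

The curve $V_n$ contains about $2^n/6$ large $2$-adic disks.
Each contains about $2^{m-1}$ captures, which lie well inside the disk and are locally conjugate.
This part of the argument adapts Gleason's reduction modulo $2$ (see \cite{Eps12})
and the Eisenstein arguments of \cite{BEK,Gok19,BG}.
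The main point is to connect different disks.
If a Galois orbit were small, Siegel's lemma would give a function on $V_n$
with many more zeros than poles in each disk that the orbit meets.
The resulting $2$-adic gain has order $2^m$, while the loss at all places together is $O(m+n)$.
This use of an auxiliary function is modeled on work of Bombieri \cite{Bom} and D\`ebes \cite{Deb}
on Weil's decomposition theorem and Hilbert irreducibility.

Two further facts are needed. First, we must show that every Galois orbit
has a definite proportion of its points in the disks.
We deduce this from the multiplier bounds of Benedetto, Ingram, Jones, and Levy \cite{BIJL}.
Second, $V_n$ must be irreducible over $\QQ$.
This is known when the Gleason polynomial of period $n$ is irreducible,
and hence for $n\leq 19$; see Ramadas \cite{Ram}. We include a proof for all $n$.

The paper is organized as follows.
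In Section~\ref{sec:local}, we construct the disks and factor $Q$ on them.
In Section~\ref{sec:heights}, we show that every orbit meets the disks,
and in Section~\ref{sec:irr}, we show that $V_n$ is irreducible.
We prove Theorem~\ref{thm:main} and Corollary~\ref{cor:density} in Section~\ref{sec:main}.

\section{Local results}
\label{sec:local}
In this section we work in $\CC_2$, with $|2|=1/2$, and a bar denotes reduction.
Let $E\subseteq\CC_2$ be the completion of the maximal unramified extension of $\QQ_2$,
and let $W$ be its ring of integers. Write $s:=2t$, and define
\[ \calG:=\{(t,c)\in\CC_2^2 : |t|<2,\ |c|=1\}. \]
For $(t,c)\in\calG$, the map $f_{t,c}$ has good reduction
$\bar f_\alpha(z):=\alpha/(z^2+\alpha)$, where $\alpha=\bar c$.
Let $\calA_n$ be the set of $\alpha\in\Fbar^{\times}$ for which $\infty$ has exact period $n$ under $\bar f_\alpha$.

\begin{lemma}
\label{lem:inj}
Suppose that $g\in\CC_2(z)$ has good reduction and that $\bar g'=0$.
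Then distinct periodic points of $g$ have distinct reductions.
In particular, reduction preserves exact periods.
\end{lemma}

\begin{proof}
On each residue disk, $g$ is given in local coordinates by a series $\sum b_ku^k$
with all $|b_k|\leq 1$ and $|b_1|<1$.
Hence $g$ strictly decreases the distance between two distinct points of a residue disk,
and they cannot both be periodic.
\end{proof}

\begin{lemma}
\label{lem:disks}
There are series $\gamma_\alpha\in W[[s]]$, for $\alpha\in\calA_n$, with $\gamma_\alpha(0)$ reducing to $\alpha$,
such that the following hold.
\begin{itemize}
\item[(a)] The set $V_n(\CC_2)\cap\calG$ is the disjoint union of the disks
\[ \Delta_\alpha:=\{(t,\gamma_\alpha(2t)) : |t|<2\}. \]
On each of them, $z_1,\ldots,z_{n-1}$ are elements of $W[[s]]$ that are distinct modulo $\frm:=(2,s)$.
\item[(b)] The disks $\Delta_\alpha$ and $\Delta_{\alpha^2}$ lie on the same $\QQ$-irreducible component of $V_n$.
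\item[(c)] We have $\#\calA_n\geq\nu(n)/6$.
\end{itemize}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:inj}, every point of $V_n(\CC_2)\cap\calG$ has $\bar c\in\calA_n$.
Fix $\alpha\in\calA_n$ and a lift $c_0\in W$.
The functions $z_1,\ldots,z_{n-1}$ and $P$ lie in the local ring $W[[s,c-c_0]]$,
since all denominators that occur are units there. Modulo the maximal ideal,
\begin{equation}
\label{eq:dP}
P\equiv 0 \quad\text{and}\quad
\frac{\partial P}{\partial c}=1+(2z_{n-1}-s)\frac{\partial z_{n-1}}{\partial c}\equiv 1 .
\end{equation}
By Weierstrass preparation, $P$ is a unit times $c-\gamma_\alpha(s)$ for a unique $\gamma_\alpha$. This proves~(a).

Since $W[[s]][1/2]$ is a domain, $\Delta_\alpha$ lies on a single $\QQ$-irreducible component.
By uniqueness, the Frobenius automorphism of $W$ takes $\gamma_\alpha$ to $\gamma_{\alpha^2}$.
A polynomial over $\QQ$ that vanishes on $\Delta_\alpha$ therefore vanishes on $\Delta_{\alpha^2}$, proving~(b).

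There are $\nu(n)$ points $\xi\in\Fbar$ of exact period $n$ under $z^2$.
For each, conjugating $z^2$ by the M\"obius map that takes $(\xi,\xi^2,\xi^4)$ to $(\infty,0,1)$
gives $\bar f_\alpha$ for some $\alpha\in\calA_n$.
Two points giving the same $\alpha$ differ by a M\"obius map that commutes with $z^2$.
Such a map permutes $0,1,\infty$, and (c) follows.
\end{proof}

Now fix $m\geq 2$ and $1\leq\ell\leq n-1$, and set
\[ w:=2^{m-1} \quad\text{and}\quad \rho:=2^{w/2}. \]
We use $t$ as the coordinate on $\Delta_\alpha$, and we write $\|\cdot\|$ for the supremum norm on
$|t|\leq\sqrt2$. This norm is multiplicative.

\begin{prop}
\label{prop:factor}
Let $\alpha\in\calA_n$. On $\Delta_\alpha$ we have $Q=A/B$, where $A,B\in E[[t]]$ converge for $|t|<2$
and have the following properties.
\begin{itemize}
\item[(a)] The zeros of $A$ are exactly the points of $\calC_{m,n,\ell}$ on $\Delta_\alpha$.
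There are at least $w-1$ of them. They are simple, they satisfy $|t|<\sqrt2$,
and they are all conjugate over $E$.
\item[(b)] At each zero of $A$, we have $0<|B|\leq 2$.
\item[(c)] We have $\rho/2\leq\|A\|\leq\rho$ and $\|B\|\leq\rho$.
\end{itemize}
\end{prop}

\begin{proof}
Lift $f$ to $F(X,Y):=(\gamma_\alpha Y^2,\,X^2-sXY+\gamma_\alpha Y^2)$, and define
\[ (B_1,B):=F^{m-1}(t,1) \quad\text{and}\quad A_0:=B_1+(z_\ell-s)B . \]
Thus $y_{m-1}=B_1/B$ and $y_{m-1}+z_\ell-2t=A_0/B$.
Set $A:=A_0/(t-z_\ell)$ if $n\mid m-1$, and $A:=A_0$ otherwise.

We view $B_1$, $B$, and $A_0$ as polynomials in $t$ of degree at most $w$ with coefficients in $W[[s]]$.
In particular,
\begin{equation}
\label{eq:Bbound}
|B|\leq\max\{1,|t|\}^w \quad\text{for } |t|<2 .
\end{equation}
The coefficient of $t^w$ in $(B_1,B)$ is $(\xi,\eta):=F^{m-1}(1,0)$, which represents $z_{m-1}$.
Modulo $\frm$, the map $F$ is coordinatewise squaring followed by an invertible linear map.
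Hence $(\xi,\eta)\not\equiv(0,0)$, and
\begin{equation}
\label{eq:Amod}
A_0\equiv\beta_1t^w+\beta_0 \pmod{\frm}, \quad\text{where } (\beta_1,\beta_0)\in\Fbar^{\,2}\smallsetminus\{(0,0)\}.
\end{equation}
We also note that for $1\leq i\leq n-1$, the function $t-z_i$ has exactly one zero $t_i$ in $|t|<2$,
and that this zero is simple and lies in $W$. Indeed, $z_i$ is a series in $2t$ over $W$.

\textbf{Case 1}. Suppose that $\ell\not\equiv m-1\pmod n$.
Then $z_{m-1}$ and $z_\ell$ are distinct modulo $\frm$,
so the leading coefficient $\xi+(z_\ell-s)\eta$ of $A_0$ is a unit.
Hence $|A_0|=|t|^w$ for $1<|t|<2$.

Choose $1\leq i\leq n-1$ with $i+m-1\equiv\ell\pmod n$.
At $t=t_i$ we have $y_{m-1}=z_\ell$. By good reduction, $B(t_i)$ is a unit, and
\[ A_0(t_i)=2\big(z_\ell(t_i)-z_i(t_i)\big)B(t_i). \]
By \eqref{eq:Amod}, the series $A_0\in W[[t-t_i]]$ is congruent modulo $2$ to a unit constant times $(t-t_i)^w$.

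If $n\nmid m-1$, then $i\neq\ell$, and so $|A_0(t_i)|=1/2$.
The Newton polygon shows that $A=A_0$ has exactly $w$ zeros, all with $|t-t_i|=2^{-1/w}$.
Also $\|A\|=\rho$.

If $n\mid m-1$, then $i=\ell$, and $A_0(t_i)=0$. We have
\[ A_0/B=\big(f^{m-1}(t)-f^{m-1}(z_\ell)\big)+2(z_\ell-t). \]
The first term vanishes to order at least $2$ at $t_i$, because $t$ is a critical point of $f^{m-1}$.
Hence $|A_0'(t_i)|=1/2$.
It follows that $A$ is analytic and has exactly $w-1$ zeros, all with $|t-t_i|=2^{-1/(w-1)}$.
Also $\|A\|=\rho/\sqrt2$. Note that $m\geq4$ here, so $w-1>1$.

\textbf{Case 2}. Suppose that $\ell\equiv m-1\pmod n$.
Then $n\nmid m-1$, the series $\eta$ is a unit, and $\xi=z_\ell\eta$. By \eqref{eq:Amod},
\[ A=2\eta(z_\ell-t)t^w+b_{w-1}t^{w-1}+\cdots+b_1t+b_0, \]
where $b_1,\ldots,b_{w-1}\in\frm$ and $b_0$ is a unit.
Elements of $\frm$ have absolute value at most $\max\{1,|t|\}/2$.
With $r:=2^{1/(w+1)}$, we therefore have $|A|=1$ for $|t|<r$, and $|A|=|t|^{w+1}/2$ for $r<|t|<2$.
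Thus $A$ has exactly $w+1$ zeros, all with $|t|=r<\sqrt2$. Also $\|A\|=\rho/\sqrt2$.

\medskip

In every case, the zeros of $A$ are the roots of a polynomial over $E$ of some degree $e\geq 2$,
and each of them generates an extension of $E$ with ramification index at least $e$.
That polynomial is therefore irreducible. So the zeros are simple and conjugate, and none lies in $E$.

At a zero of $A$ we have $B\neq0$, since $B_1$ and $B$ have no common zero.
Hence $y_{m-1}=2t-z_\ell$ and $y_m=z_{\ell+1}$.
If $y_{m-1}$ were periodic, it would equal $z_\ell$, forcing $t=t_\ell\in E$.
Thus the zero is a capture of type $(m,n,\ell)$.
Conversely, such a capture satisfies $y_{m-1}=2t-z_\ell$ and $t\neq z_\ell$, so it is a zero of $A$.
This proves~(a), and the bounds on $B$ follow from \eqref{eq:Bbound}.
\end{proof}

\section{Heights and reduction at $2$}
\label{sec:heights}
For a place $v$ of a number field $K$, let $|\cdot|_v$ extend the standard absolute value on $\QQ$,
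and set $n_v:=[K_v:\QQ_v]/[K:\QQ]$. We write $h$ for the absolute logarithmic Weil height.
Let $\Pi$ denote the product of the three fixed point multipliers of $f_{t,c}$.
Our goal in this section is the following result, which applies both to captures and to bitransitive centers.

\begin{prop}
\label{prop:global}
There are absolute constants $C_0,\delta>0$ with the following property.
Let $x=(t,c)\in V_n(\Qbar)$, and suppose that $f_{t,c}$ is PCF and has no fixed critical point. Then:
\begin{itemize}
\item[(a)] The numbers $t$ and $c$, and all preperiodic points of $f_{t,c}$, have height at most $C_0$.
\item[(b)] A proportion at least $\delta$ of the embeddings $\QQ(x)\to\CC_2$ satisfy $|\Pi|<1$.
Each of these takes $x$ into $\calG$.
\end{itemize}
\end{prop}

We begin with the last assertion.

\begin{lemma}
\label{lem:Pi}
If $(t,c)\in V_n(\CC_2)$ and $|\Pi|<1$, then $(t,c)\in\calG$.
\end{lemma}

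\begin{proof}
The fixed points of $f$ are the roots of $z^3-2tz^2+cz-c$, and at each of them
$f'(z)=-2(z-t)z^2/c$. Taking the product gives
\[ \Pi=4s-8-s^3/c . \]
If $|c|>\max\{1,|s|\}$, then $f$ maps the closed unit disk into itself,
so the orbit of $0$ never reaches $\infty$. Hence $|c|\leq\max\{1,|s|\}$.
If $|s|\geq1$, it follows that $|s^3/c|\geq|s|^2>|4s-8|$, and so $|\Pi|\geq1$.
Therefore $|s|<1$ and $|c|\leq1$, and the hypothesis gives $|s|^3<|c|$.

Suppose that $|c|<1$, and choose $b$ with $b^3=c$. Then
\[ b^{-1}f(bz)=\frac{1}{z^2-(s/b)z+b} \]
has good reduction $1/z^2$. By Lemma~\ref{lem:inj}, we get $n=2$, a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:global}]
Let $K$ be a number field containing $t$, $c$, and the fixed point multipliers $\lambda_1,\lambda_2,\lambda_3$.
These multipliers are nonzero. Since $f$ is PCF, we have $|\lambda_i|_v>1$ at each archimedean place.
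By \cite[Theorem~1.2 and Corollary~1.3]{BIJL}, any nonzero fixed point multiplier of a quadratic PCF map satisfies
\begin{equation}
\label{eq:BIJL}
|\lambda_i|_v\geq1 \text{ if } v\nmid2, \qquad |\lambda_i|_v\geq\tfrac14 \text{ if } v\mid2,
\qquad h(\lambda_i)\leq\log4 .
\end{equation}

The map $f$ is conjugate to $g(z):=z(z+\lambda_1)/(\lambda_2z+1)$, whose coefficients have bounded height.
Hence $|h(g(z))-2h(z)|$ is bounded by an absolute constant, and so is the height of any preperiodic point of $g$.
The conjugacy from $g$ to $f$ takes three periodic points to $\infty,0,1$, so it has bounded height too.
This proves~(a).

Let $v$ be archimedean. The fixed point formula $\sum_i1/(1-\lambda_i)=1$ says that
$\sum_i(1+\lambda_i)/(1-\lambda_i)=-1$. Taking real parts, we obtain
\[ \sum_{i=1}^3\frac{|\lambda_i|_v^2-1}{|\lambda_i-1|_v^2}=1 . \]
One of the terms is at least $1/3$. Setting $u_v:=\max_i\log^+|\lambda_i-1|_v^{-1}$, we deduce that
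\[ \log|\Pi|_v\geq\tfrac12\log\big(1+\tfrac13e^{-2u_v}\big). \]
The right side is convex and decreasing in $u_v$, and
$\sum_{v|\infty}n_vu_v\leq\sum_ih(\lambda_i-1)\leq3\log8$. By Jensen's inequality,
\[ \sum_{v|\infty}n_v\log|\Pi|_v\geq\delta_0:=\tfrac12\log\big(1+\tfrac13\cdot8^{-6}\big). \]
The product formula and \eqref{eq:BIJL} now give $\sum_{v|2}n_v\log|\Pi|_v\leq-\delta_0$.
On the other hand, $\log|\Pi|_v\geq-6\log2$ for each $v\mid2$.
Together with Lemma~\ref{lem:Pi}, this proves~(b) with $\delta:=\delta_0/(6\log2)$.
\end{proof}

\section{$V_n$ is irreducible over $\QQ$}
\label{sec:irr}
This section is devoted to the following statement.

\begin{prop}
\label{prop:irr}
For every $n\geq3$, the curve $V_n$ is irreducible over $\QQ$.
\end{prop}

Let $\Rat_2$ be the variety of complex quadratic rational maps.
Let $\calX$ be the variety of pairs $(f,z)$, where $f\in\Rat_2$ and $z$ has exact period $n$ and multiplier
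$\lambda\neq1$. It is \'etale over $\Rat_2$, and hence smooth.
It is also irreducible. Indeed, it is a finite covering over the open set where $f^n$ has only simple fixed points,
and the restriction of this covering to the polynomials $z^2+c$ is connected by Bousch's theorem \cite{Bou}. Define
\[ \calZ:=\{\lambda=0\}\ \subseteq\ \calY:=\{|\lambda|<1\}\ \subseteq\ \calX . \]
We will label the points of $\calZ$ by components of $V_n$, and then extend the labeling to $\calY$.
We need two lemmas. The first uses a degeneration of the kind studied by Epstein \cite{Eps00}.

\begin{lemma}
\label{lem:conn}
The set $\calY$ is connected.
\end{lemma}

\begin{proof}
Let $\zeta$ be a primitive $n$-th root of unity. Over the field $\CC(\tau)((\varepsilon))$, consider
\[ f(z)=\zeta z\Big(1+\varepsilon+\frac{\tau\varepsilon^2}{z-1}\Big). \]
Modulo $\varepsilon^2$, this map sends $1+\varepsilon u$ to $\zeta(1+\varepsilon(u+1+\tau/u))$,
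and for $0<k<n$ it sends $\zeta^k(1+\varepsilon u)$ to $\zeta^{k+1}(1+\varepsilon(u+1))$.
In the coordinate $u$, then, $f^n$ is $u+n+\tau/u+O(\varepsilon)$.
By Hensel's lemma at $u=-\tau/n$, we obtain a $\CC(\tau)((\varepsilon))$-point of $\calX$ with
$\lambda=1-n^2/\tau+O(\varepsilon)$.

Let $S$ be the integral closure of $\CC[\lambda]$ in $\CC(\calX)$.
Its elements are regular on $\calX$, and by integrality their values at our point lie in $\CC(\tau)[[\varepsilon]]$.
Setting $\varepsilon=0$ gives a homomorphism $S\to\CC(\tau)$.
It is injective on $\CC[\lambda]$, and hence on $S$.
Since the image of $\lambda$ generates the field $\CC(\tau)$, we conclude that $\CC(\lambda)$
is algebraically closed in $\CC(\calX)$.
By Bertini's theorem, all but finitely many fibers of $\lambda:\calX\to\CC$ are nonempty and irreducible.

Suppose that $\calY$ is the disjoint union of two nonempty open sets.
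Their images under $\lambda$ are open and have finite intersection, so they are disjoint.
They also cover all but finitely many points of the unit disk $\DD$, which is impossible.
\end{proof}

Given $(f,z)\in\calZ$, mark a critical point in the cycle of $z$. This determines a point of $V_n(\CC)$.
Since $V_n$ is smooth, that point lies on a unique $\QQ$-irreducible component, which we call $\Lambda(f,z)$.

\begin{lemma}
\label{lem:label}
The label $\Lambda$ is well defined and locally constant on $\calZ$.
\end{lemma}

\begin{proof}
The components of $V_n$ are disjoint, and critical points move continuously.
It therefore suffices to show that when both critical points lie in the cycle,
the two resulting points $x,x'\in V_n$ lie on the same component.

Here $x$ is a bitransitive center, say with $t=z_a$, and $x'$ is defined over $\QQ(x)$.
By Proposition~\ref{prop:global}, there is an embedding $\QQ(x)\to\CC_2$ with $|\Pi|<1$.
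Since $\Pi$ is a conjugacy invariant, Lemmas~\ref{lem:Pi} and~\ref{lem:disks} give
$x\in\Delta_\alpha$ and $x'\in\Delta_{\alpha'}$ for some $\alpha,\alpha'\in\calA_n$.

Normalize cross-ratios by $[\infty,0,1,z]=z$. Since the cycle reduces injectively, we have
\[ \frac{\alpha}{1+\alpha}=[\bar z_0,\bar z_1,\bar z_2,\bar z_3]
\quad\text{and}\quad
\frac{\alpha'}{1+\alpha'}=[\bar z_a,\bar z_{a+1},\bar z_{a+2},\bar z_{a+3}]. \]
The map $\bar f_\alpha$ is a M\"obius transformation composed with Frobenius, so it squares cross-ratios.
Hence $\alpha'=\alpha^{2^a}$, and Lemma~\ref{lem:disks}(b) applies.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:irr}]
Every component of $V_n$ is a value of $\Lambda$.
By Lemma~\ref{lem:conn}, it suffices to extend $\Lambda$ to a locally constant function on $\calY$.
We use the surgery of Douady, Hubbard, and Sullivan that changes an attracting multiplier; see \cite[Chapter~4]{BF}.

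\textbf{Step 1}. We first describe the surgery. Let $(f,z)\in\calY$.
Some component $\Omega_0$ of the immediate basin of the cycle contains a critical point.
The Julia set of a quadratic map is connected unless both critical orbits converge to one fixed point
\cite[Lemma~8.2]{Mil93}. Hence the components of the immediate basin are simply connected.
Identify each with $\DD$ by a Riemann map taking its periodic point to $0$.
Then $f:\Omega_0\to f(\Omega_0)$ becomes $\beta_a$ for some $a\in\DD$, where
\[ \beta_b(u):=e^{i\vartheta}u\,\frac{u-b}{1-\bar bu} \]
and $\vartheta$ is a fixed real number.

Fix a smooth function $\chi:\RR\to[0,1]$ equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$.
Write $u=e^{-p+iq}$. For $0\leq\theta\leq1$ and $R$ large, define
\[ \tilde\beta(u):=\beta_{b(u)}(u), \quad\text{where}\quad
b(u):=\Big(1-\theta\chi\big(R^{-1}\log(1/p)\big)\Big)a . \]
This map is holomorphic outside the annulus $e^{-2R}\leq p\leq e^{-R}$.
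Near the unit circle, write $\beta_b(u)=e^{-p'+iq'}$.
Then $p'=pk(b,p,q)$ for a smooth positive function $k$, and $\partial q'/\partial q=k$ when $p=0$.
Since $\partial b/\partial p=O(1/(Rp))$, the Jacobian matrix of $\tilde\beta$ on the annulus is
\[ \begin{pmatrix} k+O(1/R) & O(p)\\ O(1/(Rp)) & k+O(p)\end{pmatrix}. \]
Its determinant is positive for all large $R$, uniformly for $a$ in a compact subset of $\DD$.
Replacing $\beta_a$ by $\tilde\beta$ on $\Omega_0$ therefore turns $f$ into a quasiregular map $g$ of degree~$2$.
This map does not depend on the choice of Riemann maps.

On each compact subset of $\DD$ we have $|\tilde\beta(u)|\leq\kappa|u|$ for some $\kappa<1$,
and the other maps along the cycle do not increase $|u|$.
So the immediate basin is still attracted to the cycle, and each $g$-orbit meets the annulus a bounded number of times.
Pull back the standard conformal structure from a neighborhood of the cycle,
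and keep the standard structure outside the basin.
The result is invariant and has bounded dilatation.
Straightening it conjugates $(g,z)$ to a point $G_\theta\in\calY$, defined up to M\"obius conjugacy.
We have $G_0=(f,z)$ and $G_1\in\calZ$.

\textbf{Step 2}. Next we record a continuity property.
Suppose that the data $(f_j,z_j,\theta_j,R_j)$ converge to $(f,z,\theta,R)$,
and perform the surgery on $f_j$ in the continuation of $\Omega_0$.
Compact subsets of the basin persist under perturbation, as do repelling periodic points.
So the components of the immediate basin converge in the sense of Carath\'eodory,
and suitably normalized Riemann maps converge locally uniformly.
Hence $g_j\to g$ uniformly, and the straightening maps have uniformly bounded dilatation.
After normalizing them, every subsequence of the straightened pairs has a further subsequence
converging to a quasiconformal conjugate of $G_\theta$.
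Scaling the Beltrami coefficient joins that limit to $G_\theta$ by a path of quasiconformal conjugates.

It follows that $\Lambda(G_1)$ is a locally constant function of $(f,z,R)$.
In particular, it does not depend on $R$.
Likewise, if both critical points of $f$ lie in the immediate basin,
then the hyperbolic component containing $G_\theta$ does not depend on $\theta$.

\textbf{Step 3}. We claim that $\Lambda(G_1)$ does not depend on the choice of $\Omega_0$.
There is a choice only when $f$ lies in a bitransitive hyperbolic component,
and by Step~2, both choices give superattracting maps in that component.
By \cite[Section~9]{Mil12}, such a component, after marking the fixed points, is homeomorphic to $\DD^2$.
The point $(a_1,a_2)$ corresponds to a map acting on its two critical Fatou components
by Blaschke products with zeros $\{0,a_1\}$ and $\{0,a_2\}$, with the cycle at $0$.
The superattracting locus is thus $\{a_1a_2=0\}$, which is connected.
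The claim follows from Lemma~\ref{lem:label}.

Hence $(f,z)\mapsto\Lambda(G_1)$ is a well-defined, locally constant function on $\calY$.
If $(f,z)\in\calZ$, we may choose $\Omega_0$ so that $a=0$, and then $g=f$.
So this function extends $\Lambda$, as desired.
\end{proof}

\section{$\calC_{m,n,\ell}$ when $m$ is large}
\label{sec:main}
In this section, we prove Theorem~\ref{thm:main} and Corollary~\ref{cor:density}.
We first bound the Taylor coefficients of functions on $V_n$ with respect to $Q$.
Although $Q$ has exponentially large degree, the bound is linear in $m+n$.

\begin{lemma}
\label{lem:size}
There is an absolute constant $C_1$ with the following property.
Let $x\in\calC_{m,n,\ell}$, and set $K:=\QQ(x)$. Then $Q$ is a local parameter on $V_n$ at $x$.
Moreover, there are real numbers $R_v\geq1$, almost all equal to $1$, such that
\[ \sigma:=\sum_vn_v\log R_v\leq C_1(m+n), \]
and such that the expansions of $t-t(x)$ and $c-c(x)$ in $K[[Q]]$ converge and are bounded by $1$
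on the disk $|Q|_v<1/R_v$, for every place $v$ of $K$.
\end{lemma}

\begin{proof}
Let $J\in K$ be the Jacobian determinant of $(P,Q)$ with respect to $(t,c)$ at $x$.
By Proposition~\ref{prop:global}(b), some embedding takes $x$ into a disk $\Delta_\alpha$.
There $\partial P/\partial c\neq0$ by \eqref{eq:dP},
and $Q$ has a simple zero along $\Delta_\alpha$ by Proposition~\ref{prop:factor}.
Hence $J\neq0$, and $Q$ is a local parameter.

\textbf{Step 1}. We find a bidisk on which $P$ and $Q$ are small.
Following the two critical orbits, we can compute $P$ and $Q$ from $t$, $c$, and $1$
by $O(m+n)$ operations, each of which is an addition, a subtraction, a multiplication, or an inversion.
We never invert a function that vanishes at $x$, because $z_1,\ldots,z_{n-1}$ and $y_0,\ldots,y_{m-1}$
are finite at $x$, and $t\neq z_\ell$.
By Proposition~\ref{prop:global}(a), the values at $x$ of all the intermediate results have height $O(1)$.

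Set $H_v(a):=\max\{|a|_v,|a|_v^{-1}\}$ for $a\in K^\times$, and $H_v(0):=1$.
For the $k$-th operation, let $\mu_{k,v}$ be the product of $H_v(a)^2$ over the values $a$ of its inputs at $x$,
multiplied by $3$ if $v$ is archimedean.
If the inputs move by less than $\eta$, where $\eta\leq1/\mu_{k,v}$,
then the output remains defined and moves by less than $\mu_{k,v}\eta$.
Define $\epsilon_v:=\prod_k\mu_{k,v}^{-1}$.
By induction on $k$, the functions $P$ and $Q$ are analytic and of absolute value less than $1$
on the open bidisk of radius $\epsilon_v$ about $x$.
We have $\epsilon_v=1$ for almost all $v$. Since $\sum_vn_v\log H_v(a)=2h(a)$, we also have
\begin{equation}
\label{eq:eps}
\sum_vn_v\log(1/\epsilon_v)=O(m+n).
\end{equation}

\textbf{Step 2}. We apply the inverse function theorem in the following form.
Let $\Theta$ be an analytic self-map of the open unit bidisk over $\CC_v$ fixing $0$,
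with linear part $L$ and $d:=\det L\neq0$. Then $|d|_v\leq1$, and the local inverse of $\Theta$
is analytic on the open bidisk of radius $b_v|d|_v^2$, with values in the unit bidisk.
Here $b_v=1$ for finite $v$, and $b_v\in(0,1]$ is an absolute constant for archimedean $v$.
Indeed, for finite $v$, the series $d^{-1}L^{-1}\Theta(du)$ has integral coefficients and is tangent to the identity,
so its inverse has integral coefficients.
For archimedean $v$, the statement follows from the Schwarz lemma, the Cauchy estimates,
and the contraction principle on a bidisk whose radius is a small constant times $|d|_v$.

After rescaling the bidisk of Step~1, the map $(P,Q)$ has $|d|_v=\epsilon_v^2|J|_v$.
Restricting its inverse to $P=0$, we see that we may take
\[ R_v:=\big(b_v\epsilon_v^4|J|_v^2\big)^{-1}. \]
The bound on $\sigma$ follows from \eqref{eq:eps} and the product formula for $J$.
\end{proof}

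We will use Siegel's lemma in the following relative form, a consequence of \cite[Theorem~2.9.19]{BoGu}.
Consider at most $M$ homogeneous linear equations in $L$ unknowns over a number field of degree $D$, where $DM<L$.
If the coefficient vector of each equation has projective height at most $h_0$,
then there is a nonzero solution $(p_j)$ in rational integers with
\begin{equation}
\label{eq:siegel}
\log\max_j|p_j|\leq\frac{DM}{L-DM}\Big(h_0+\tfrac12\log L\Big).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The lower bound on $\#\calC_{m,n,\ell}$ follows from Lemma~\ref{lem:disks}(c) and Proposition~\ref{prop:factor}(a).
By Proposition~\ref{prop:irr}, $\QQ(V_n)$ is a field. Set $N:=[\QQ(V_n):\QQ(Q)]$.
Then $Q$ has at most $N$ zeros on $V_n$, so it suffices to show that every $x\in\calC_{m,n,\ell}$
has degree greater than $N/2$.

Suppose instead that $K:=\QQ(x)$ has degree $D\leq N/2$.
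We keep the notation $w=2^{m-1}$ and $\rho=2^{w/2}$, and we may assume that $w>16$.
Let $T$ be a large integer. Implied constants in this proof may depend on everything except $T$.

\textbf{Step 1}. We construct the auxiliary function.
Choose monomials $e_1,\ldots,e_N$ in $t$ and $c$ that form a basis of $\QQ(V_n)$ over $\QQ(Q)$,
and expand them at $x$ as $e_i=\sum_ke_{i,k}Q^k$.
By Lemma~\ref{lem:size} and the Cauchy estimates, there are constants $M_v\geq1$, almost all equal to $1$, with
\begin{equation}
\label{eq:coeff}
|e_{i,k}|_v\leq M_vR_v^k \quad\text{for all } i,k,v .
\end{equation}
We seek rational integers $p_{ij}$, not all zero, such that
\[ \Psi:=\sum_{i=1}^N\sum_{j=0}^{3T-1}p_{ij}\,Q^je_i \]
vanishes to order at least $4T$ at $x$.
This imposes $4T$ linear equations over $K$ on $3NT$ unknowns.
By \eqref{eq:coeff}, each equation has height at most $4T\sigma+O(1)$.
Since $4DT\leq2NT$, inequality~\eqref{eq:siegel} gives a solution with
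\begin{equation}
\label{eq:pbound}
\log\max|p_{ij}|\leq8T\sigma+O(\log T).
\end{equation}

The function $\Psi$ is a nonzero element of the field $\QQ(V_n)$. Hence its expansion at $x$ is
$\psi Q^U+\cdots$ for some $\psi\in K^\times$ and $U\geq4T$. By \eqref{eq:coeff},
\begin{equation}
\label{eq:trivial}
|\psi|_v\leq M_vR_v^U\cdot
\begin{cases} 1 & \text{ if } v\nmid\infty,\\ 3NT\max|p_{ij}| & \text{ if } v\mid\infty. \end{cases}
\end{equation}

\textbf{Step 2}. We improve this bound at the places $v\mid2$ that take $x$ into $\calG$.
At such a place, $x$ lies on a disk $\Delta_\alpha$. Write $Q=A/B$ as in Proposition~\ref{prop:factor}. Then
\[ B^{3T}\Psi=\sum_{i,j}p_{ij}\,A^jB^{3T-j}e_i \]
is a series in $E[[t]]$ of norm $O(\rho^{3T})$, and it vanishes to order $U$ at $x$.
The zeros of $A$ are simple, and they are all conjugate to $x$ over $E$.
So $B^{3T}\Psi$ vanishes to order $U$ at each of them, and
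\[ \Xi:=B^{3T}\Psi/A^U \]
is analytic on $|t|\leq\sqrt2$. By Proposition~\ref{prop:factor}(c), we have $\|\Xi\|=O(2^U\rho^{3T-U})$.
Now $\psi=\Xi(x)B(x)^{U-3T}$, where $|B(x)|\leq2$ and $U-3T\geq U/4$. Therefore
\begin{equation}
\label{eq:gain}
\log|\psi|_v\leq U\log4-\frac U4\log\rho+O(1)=-U\Big(\frac w8-2\Big)\log2+O(1).
\end{equation}

\textbf{Step 3}. By Proposition~\ref{prop:global}(b), the weights $n_v$ of the places in Step~2 sum to at least $\delta$.
Use \eqref{eq:gain} at those places, and \eqref{eq:pbound} and \eqref{eq:trivial} at all others.
The product formula gives
\[ 0=\sum_vn_v\log|\psi|_v\leq U\sigma+8T\sigma-\delta U\Big(\frac w8-2\Big)\log2+O(\log T). \]
We divide by $U\geq4T$ and let $T\to\infty$, to obtain
\[ \delta\,(2^{m-4}-2)\log2\leq3\sigma\leq3C_1(m+n). \]
If $m\geq\log_2n+C$, then $m\geq C$ and $(m+n)2^{-m}\leq m2^{-m}+2^{-C}$.
Since $\delta$ and $C_1$ are absolute, the displayed inequality is false once $C$ is a sufficiently large absolute constant.
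This contradiction proves the theorem.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
We may assume that $k$ is large. Implied constants are now absolute.
Theorem~\ref{thm:main} applies to every type $(k-n,n,\ell)$ with $3\leq n\leq k/2$.
There are $\gg k^2$ such types, and each has $\gg2^k$ centers.
On the other hand, there are $O(k\log k)$ capture types of size $k$ to which the theorem does not apply,
and there are $O(k)$ bitransitive or disjoint portraits of size $k$.
It therefore suffices to show that each of these portraits has $O(2^k)$ centers.

The captures of type $(k-2,2,1)$ occur in the family $1/(z^2-2tz)$,
where they satisfy a nontrivial equation of degree $O(2^k)$ in $t$.
Every other portrait has a critical point of some period $n\geq3$.
Its centers are then zeros on $V_n$ of a function of the form
\[ y_{k-n-1}+z_\ell-2t, \qquad y_{k-n}-t, \qquad\text{or}\qquad z_a-t . \]
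By Thurston rigidity, this function is not identically zero.
The curve $V_n$ has degree $O(2^n)$, so $t$ and $c$ have degree $O(2^n)$ as functions on it.
The standard height inequality over the function field of $V_n$ then gives
$|\deg f(g)-2\deg g|=O(2^n)$ for every function $g$.
Hence $\deg y_j=O(2^{n+j})$, and since the $z_i$ are periodic, $\deg z_i=O(2^n)$.
Each of the three functions above thus has degree $O(2^k)$, as desired.
\end{proof}

\end{document}
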